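# Proper Moufang sets with free root groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture that the root groups of a proper Moufang set are nilpotent. Every group is the Hua subgroup of a Moufang set with free root groups whose little projective group is simple and has an Iwasawa decomposition. Every countable acylindrically hyperbolic group without nontrivial finite normal subgroups is the little projective group of a proper Moufang set. Finally, there are proper Moufang sets whose root groups are free of finite rank and whose little projective groups are finitely generated and simple.

## 1. Introduction

A *Moufang set* is a set $X$ with $|X|\ge 3$, together with subgroups $U_x\le\operatorname{Sym}(X)$ for $x\in X$, called *root groups*. Each $U_x$ fixes $x$ and acts regularly on $X\setminus\{x\}$, and $gU_yg^{-1}=U_{gy}$ for all $g\in U_x$ and $y\in X$. The root groups generate the *little projective group* $G^\dagger$, which is 2-transitive. The stabilizer in $G^\dagger$ of two points $\infty,0$ is the *Hua subgroup*. The Moufang set is *proper* if its Hua subgroup is nontrivial.

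Tits [Ti] introduced Moufang sets as the rank one constituents of groups with a root group datum. Questions about such groups often reduce to rank one. For example, De Medts, Gramlich and Horn [DGH] reduce the existence of Iwasawa decompositions to the existence of *transitive flips* of Moufang sets. They settle the split case and propose the study of the general one.

The basic question behind such reductions is whether every proper Moufang set is of algebraic origin. A precise form is the following.

> **Conjecture** (see [DST], and [Gr, end of §2]). The root groups of a proper Moufang set are nilpotent.

It is also recorded as an open problem in [BDS, Remark 1.1.4].

### Previous results

The conjecture holds for finite Moufang sets, by the classification of Hering, Kantor and Seitz [HKS]. All previously known proper Moufang sets come from algebraic, classical or mixed groups and their twisted forms. Their root groups are nilpotent of class at most three [BDS].

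Algebraicity has been proved under additional hypotheses. Caprace and De Medts [CD] treat Moufang sets at infinity of locally finite trees with torsion-free root groups. Grüninger [Gr] treats abelian root groups under a finite-dimensionality condition.

In the other direction, Rips, Segev and Tent [RST] constructed non-split sharply 2-transitive groups. Simple examples and finitely generated simple examples followed [AT, AG]. As Moufang sets, all of these are improper.

### New results

Each of the following theorems disproves the conjecture. To our knowledge, they give the first proper Moufang sets that are not of algebraic origin.

**Theorem 1.** *For every group $H$ there is a Moufang set with Hua subgroup $H$, non-abelian free root groups, and simple little projective group $G$.*

*Moreover, $G$ contains an involution $\tau$ interchanging $\infty$ and $0$ such that $G=C_G(\tau)\,U_\infty$ and $C_G(\tau)\cap U_\infty=1$. Thus conjugation by $\tau$ is a transitive flip and gives an Iwasawa decomposition in the sense of* [DGH].

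So even a transitive flip places no restriction on the Hua subgroup.

**Theorem 2.** *A countable acylindrically hyperbolic group $G$ is the little projective group of a Moufang set if and only if it has no nontrivial finite normal subgroup.*

*In that case the Moufang set can be chosen proper, with free root groups of infinite rank and trivial three-point stabilizers. If $G$ has no involutions, the Hua subgroup can be chosen infinite cyclic. If $G$ is finitely generated, there are $2^{\aleph_0}$ pairwise non-isomorphic such Moufang sets.*

The theorem applies to non-abelian free groups, $\mathrm{PSL}_2(\mathbb Z)$, non-cyclic torsion-free hyperbolic groups, mapping class groups of closed orientable surfaces of genus at least three, and $\operatorname{Out}(F_n)$ for $n\geq3$; see [HO].

**Theorem 3.** *For every integer $r\ge4$ there is a Moufang set whose root groups are free of rank $r$, whose Hua subgroup has order two, and whose little projective group is finitely generated and simple.*

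We do not settle the separate conjectures on special Moufang sets and on Moufang sets with abelian root groups.

### Method

Root groups amount to a retraction from a point stabilizer onto a two-point stabilizer. We build 2-transitive actions while controlling both stabilizers.

Joining orbits of pairs by free products and HNN extensions is the method of [RST] and [TZ]. Enlarging a point stabilizer inside a fixed group $G$ by way of $G*\langle t\rangle$ follows Hull and Osin [HO]. We need in addition to lift conjugating elements to $G*\langle t\rangle$ (Proposition 4.2), which we do with projection estimates in the style of [BBF].

The proof of Theorem 1 uses only Bass–Serre theory.

## 2. Extending permutation groups

Groups act on the left, and $c_g(x)=gxg^{-1}$. A *pair* is an ordered pair of distinct points. Stabilizers of subsets are setwise stabilizers.

**Lemma 2.1.** *Let $G$ act faithfully and 2-transitively on $X$, where $|X|\geq3$. Put $B=G_\infty$ and $H=G_{(\infty,0)}$. Let $\rho:B\to H$ be a homomorphism that is the identity on $H$, and let $U=\ker\rho$. Then the groups $U_{g\infty}=gUg^{-1}$ form a Moufang set, and $G^\dagger$ is the normal closure of $U$ in $G$.*

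*Proof.* These groups are well defined because $U\trianglelefteq B$, and they are permuted equivariantly by $G$. Since $B=U\rtimes H$, the group $U$ is regular on $B/H=X\setminus\{\infty\}$. ∎

Now let $G$ act transitively on $X$, not necessarily faithfully. Suppose we are given

- an isomorphism $\varphi:C\to C'$ between subgroups of $G$;
- a $C$-invariant set $D\subseteq X$ and a $C'$-invariant set $D'\subseteq X$;
- a bijection $f:D\to D'$ with $f(cd)=\varphi(c)f(d)$.

Put
$$\widehat G=\langle G,t\mid tct^{-1}=\varphi(c)\ \ (c\in C)\rangle .$$
Its Bass–Serre tree $T$ has vertices $wG$ and edges $wC'$, where $wC'$ joins $wG$ to $wtG$.

**Lemma 2.2.** *The $G$-set $X$ embeds in a transitive $\widehat G$-set $\widehat X$ in which $td=f(d)$ for $d\in D$, and which has the following properties.*

(a) *For $p\in\widehat X$, the vertices $wG$ with $w^{-1}p\in X$ and the edges $wC'$ with $w^{-1}p\in D'$ form a subtree $T_p$.*

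(b) *Consider objects of one of three kinds: points, pairs, or two-element subsets. Form a graph of groups with a vertex for each $G$-orbit of objects $Q$ in $X$, with group $G_Q$. For each $C$-orbit of objects $Q$ in $D$, add an edge with group $C_Q$ joining the orbits of $Q$ and $f(Q)$. Then, for an object $P$ in $X$, the stabilizer $\widehat G_P$ is the fundamental group of the component containing the orbit of $P$. Its Bass–Serre tree is $T_P=\bigcap_{p\in P}T_p$.*

(c) *If a pair in $\widehat X$ is not a translate of a pair in $X$, its stabilizer is conjugate to a subgroup of $C$ or $C'$ that fixes a point of $X$. The same holds for the stabilizer in $G$ of a point of $\widehat X\setminus X$.*

*Proof.* Let $\Sigma$ be the graph with vertex set $\widehat G\times_GX$ and edge set $\widehat G\times_{C'}D'$, where the edge $[w,d']$ joins $[w,d']$ to $[wt,f^{-1}(d')]$. The equivariance of $f$ makes this well defined. Let $\widehat X$ be the set of components of $\Sigma$.

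The natural map $\Sigma\to T$ is locally injective, so it embeds each component $p$ as a subtree $T_p$. In particular, distinct vertices $[1,x]$ lie in distinct components. This embeds $X$ in $\widehat X$, and gives $\widehat X=\widehat GX$, the formula $td=f(d)$, and (a).

For (b), send a vertex $wG$ of $T_P$ to the $G$-orbit of $w^{-1}P$, and an edge $wC'$ to the $C$-orbit of $(wt)^{-1}P$. The fibres of this map are exactly the $\widehat G_P$-orbits. Its image is connected and contains every edge incident with it, so it is the stated component. The stabilizers in $\widehat G_P$ are the corresponding conjugates of the stated groups. Bass–Serre theory gives (b).

For (c), let $(p,q)$ be such a pair. Then $T_p\cap T_q=\emptyset$, and the stabilizer of $(p,q)$ fixes the shortest path between these subtrees. It therefore fixes a vertex $wG\in T_p$ and an edge at that vertex. After conjugation by $w^{-1}$, it fixes $w^{-1}p\in X$ and lies in a $G$-conjugate of $C$ or $C'$. For the last assertion, use the path from $T_p$ to the vertex $G$. ∎

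Suppose that some $\tau\in G$ interchanges two points $\infty,0\in X$. Call a pair *joined* if it lies in the orbit of $(\infty,0)$. Write
$$B=G_\infty,\qquad H=G_{(\infty,0)},\qquad N=G_{\{\infty,0\}},\qquad \widehat B=\widehat G_\infty .$$

**Corollary 2.3.** *Let $(\infty,x)$ be an unjoined pair such that $C'=G_{\{\infty,x\}}$ is finite. Let $\psi:C'\to N$ be an embedding with $\psi^{-1}(H)=C'\cap B$. Apply Lemma 2.2 with*
$$C=\psi(C'),\quad \varphi=\psi^{-1},\quad D=\{\infty,0\},\quad f(\infty)=\infty,\quad f(0)=x.$$
*Then the following hold.*

(i) *The pair $(\infty,x)$ is joined in $\widehat X$, and $\widehat G_{\{\infty,0\}}=N$. Pairs of $X$ that remain unjoined keep their stabilizers. Pairs that are not translates of pairs of $X$ have finite stabilizers.*

(ii) *The group $\widehat B$ contains $t$. It is an HNN extension of $B$ with one or two stable letters, whose associated subgroups are isomorphic to $C'\cap B$.*

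*Proof.* The graph for two-element subsets has exactly one edge. It joins distinct vertices with groups $N$ and $C'$, and its edge group maps onto $C'$. Together with Lemma 2.2(c), this gives (i). The graph for points has one vertex, and one loop with group $C\cap H$ for each $C$-orbit on $D$. This gives (ii). ∎

## 3. Proof of Theorem 1

Let $N=H\times\langle\tau\rangle$ with $\tau$ of order two, and let $\pi:N\to H$ be the projection. For homomorphisms to $H$, write $\alpha\approx\beta$ if they differ by an inner automorphism of $H$.

A *stage* consists of a group $G\geq N$ and a transitive $G$-set $X$ with points $\infty,0$ interchanged by $\tau$, together with the following conditions and data.

**(S1)** We have $G_{(\infty,0)}=H$, and unjoined pairs have finite stabilizers.

**(S2)** There is a retraction $\rho:B=G_\infty\to H$ whose kernel $U$ is free, with a chosen basis.

**(S3)** Each finite subgroup $S\le G$ is equipped with a homomorphism $\chi_S:S\to H$, such that

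- (a) $\chi_{S'}\circ c_g|_S\approx\chi_S$ whenever $gSg^{-1}\le S'$;
- (b) $\chi_S\approx\pi|_S$ if $S\le N$, and $\chi_S\approx\rho|_S$ if $S\le B$.

One stage *extends* another if it extends all these data, including the basis of $U$, and old pairs that remain unjoined keep their stabilizers. The union of a chain of stages is a stage extending each of them.

The initial stage is $G=N$, $X=\{\infty,0\}$, $\rho=\mathrm{id}_H$ and $\chi_S=\pi|_S$.

**Extending $\chi$.** Consider an HNN extension as in Section 2 such that
$$\chi_{\varphi(S)}\circ\varphi|_S\approx\chi_S\qquad\text{for all finite }S\le C. \tag{1}$$
A finite subgroup $S\le\widehat G$ fixes a vertex $wG$ of $T$. Define
$$\widehat\chi_S=\chi_{w^{-1}Sw}\circ c_{w^{-1}}|_S,$$
taking $w=1$ if $S\le G$. Up to $\approx$, this is independent of the representative $w$, by (a). By (1), it is also the same for adjacent fixed vertices. The fixed subtree of $S$ is connected, so the choice of vertex does not matter. Computing at a vertex fixed by $S'$ shows that $\widehat\chi$ satisfies (a).

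**Step 1: joining a pair.** Let $(\infty,x)$ be unjoined, and let $C'=G_{\{\infty,x\}}$. This group is finite by (S1). Define
$$\psi:C'\to N,\qquad \psi(c)=\chi_{C'}(c)\,\tau^{e(c)},$$
where $e(c)=1$ if $c$ interchanges $\infty$ and $x$, and $e(c)=0$ otherwise.

Then $\psi^{-1}(H)=C'\cap B$. On this subgroup $\chi_{C'}\approx\rho$, and $\rho$ is injective on finite subgroups because $U$ is torsion-free. Hence $\psi$ is injective, and Corollary 2.3 applies. Part (i) gives (S1) and the condition on old pairs. Since $\chi_C\circ\psi\approx\pi\circ\psi=\chi_{C'}$, condition (1) holds and $\chi$ extends.

Let $s$ be a stable letter of $\widehat B$, conjugating a finite subgroup $S\le B$ into $B$. On $S$ we have
$$\rho\circ c_s\approx\widehat\chi_{sSs^{-1}}\circ c_s\approx\widehat\chi_S\approx\rho .$$
Thus $\rho$ extends to $\widehat\rho:\widehat B\to H$, by sending each stable letter to an element of $H$ that realizes this conjugacy. Every finite subgroup of $\widehat B$ is conjugate in $\widehat B$ into $B$, so (S3)(b) still holds.

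Let $\widehat U=\ker\widehat\rho$. It acts on $T_\infty$ with trivial edge stabilizers. It is vertex-transitive because $\widehat B=\widehat UB$, and its vertex stabilizer is $U$. Hence $\widehat U=U*F$ for a nontrivial free group $F$. We have obtained an extension in which $(\infty,x)$ is joined and the basis of $U$ has grown.

**Step 2: normal closures.** Apply Lemma 2.2 with $D=\emptyset$, where $C$ and $C'$ are either both trivial or both infinite cyclic and acting freely on $X$. By part (b), all stabilizers of points and pairs of $X$ are unchanged. By part (c), pairs that are not translates of old pairs have trivial stabilizers, and subgroups of $G$ acting freely on $X$ still act freely on $\widehat X$. Condition (1) is trivially satisfied. So we obtain an extension, and it contains unjoined pairs.

Now let $a,b\in G$ with $a\ne1$. First pass to $G*\langle t\rangle$ in this way. No nonzero power of any of
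$$t,\qquad t^{-1}b,\qquad ata^{-1}t^{-1}$$
is conjugate into $G$. Hence each generates an infinite cyclic group acting freely. Two further extensions make these three elements conjugate. Then $b=t\cdot t^{-1}b$ lies in the normal closure of $a$.

**The limit.** Given a stage $(G_n,X_n)$, apply Step 2 to all $a,b\in G_n$ with $a\neq1$. Then apply Step 1 in turn to each $x\in X_n\setminus\{\infty\}$ for which $(\infty,x)$ is still unjoined. Use transfinite induction, taking unions at limit ordinals, and call the result $(G_{n+1},X_{n+1})$.

Let $(G,X)$ be the union over $n\in\mathbb N$. The group $G$ is simple and 2-transitive, and hence acts faithfully. Step 1 was used infinitely often, so $U$ is free of infinite rank. Lemma 2.1 gives a Moufang set. By simplicity $G^\dagger=G$, so the Hua subgroup is $H$.

**The Iwasawa decomposition.** The homomorphism $\chi_{\langle\tau\rangle}$ is trivial. By (S3), a conjugate of $\tau$ lying in $B$ would therefore lie in the torsion-free group $U$. So $\tau$ has no fixed point.

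Given $x\in X$, choose $g$ with $g(\infty,0)=(x,\tau x)$. Then $g^{-1}\tau g\in H\tau$, and (S3) gives $\pi(g^{-1}\tau g)=1$. Hence $g^{-1}\tau g=\tau$, and $C_G(\tau)$ is transitive. Since $H\le C_G(\tau)$, we get $G=C_G(\tau)B=C_G(\tau)U$. An element of $C_G(\tau)\cap U$ fixes $\tau\infty=0$, so it is trivial. ∎

## 4. Specializing $G*\langle t\rangle$ to $G$

In Sections 4 and 5, $G$ is a countable acylindrically hyperbolic group with no nontrivial finite normal subgroup.

### Projections

We use two facts from [DGO], which apply to $G$ by [O4].

First, $G$ contains a hyperbolically embedded free subgroup of rank four [DGO, Theorem 6.14]. Let $a_1,\dots,a_4$ be a basis and put $E_i=\langle a_i\rangle$. The family $\{E_1,\dots,E_4\}$ is then hyperbolically embedded in $G$ with respect to some subset $\mathcal A$ [DGO, Propositions 4.28 and 4.35]. Let $\Gamma$ be the Cayley graph of $G$ for the disjoint union $\mathcal A\sqcup E_1\sqcup\dots\sqcup E_4$.

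A *coset of type $i$* is a set $Y=gE_i$. A *$Y$-edge* is an edge of $\Gamma$ with endpoints in $Y$ and label in the alphabet $E_i$.

Second, there is a constant $\kappa\geq1$ with the following property.

> If a closed path consists of a $Y$-edge labelled $a_i^k$ and at most four geodesics containing no $Y$-edge, then $|k|\le\kappa$.

This is the bound on isolated components of geodesic polygons [DGO, Proposition 4.14], combined with local finiteness of the relative metric on $E_i$.

Give a coset $Y$ of type $i$ the metric in which $y$ and $ya_i^k$ have distance $|k|$. Let $P_Y(x)$ be the set of points of $Y$ nearest to $x$ in $\Gamma$. Define
$$d_Y(x,x')=\operatorname{diam}\bigl(P_Y(x)\cup P_Y(x')\bigr),$$
where the diameter is taken in this metric on $Y$.

A geodesic from $x$ to a point of $P_Y(x)$ contains no $Y$-edge. The second fact therefore gives:

$(*)$ *If $x$ and $x'$ are joined by a concatenation of at most two geodesics containing no $Y$-edge, then $d_Y(x,x')\le\kappa$.*

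In particular $d_Y(x,x)\le\kappa$. The functions $d_Y$ are finite and symmetric, satisfy the triangle inequality, and satisfy $d_{gY}(gx,gx')=d_Y(x,x')$. They have three further properties.

**(P1)** For each $x$, only finitely many cosets $Y$ satisfy $d_Y(1,x)>\kappa$.

**(P2)** If $Y\ne Z$ are cosets, then $d_Y(z,z')\le\kappa$ for all $z,z'\in Z$.

**(P3)** If $Y\ne Z$ are cosets and $x\in G$, then either $d_Z(x,y)\le\kappa$ for all $y\in Y$, or $d_Y(x,z)\le\kappa$ for all $z\in Z$.

For (P1), apply $(*)$ to a geodesic from $1$ to $x$. For (P2), apply it to a $Z$-edge. For (P3), take a geodesic from $x$ to a point of $P_Y(x)$. If it has no $Z$-edge, extend it to $y$ by at most one $Y$-edge; this gives the first alternative. Otherwise, follow it until it meets $Z$ and continue to $z$ by at most one $Z$-edge; this gives the second.

Put $\|x\|=\sup_Yd_Y(1,x)$, which is finite by (P1). Then $\|x^{-1}\|=\|x\|$ and $\|xy\|\le\|x\|+\|y\|$. Call a subset of $G$ *thin* if $\|\cdot\|$ is bounded on it. Finite sets are thin. So are inverses, finite unions and finite products of thin sets.

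**Lemma 4.1.** *Let $L\ge\kappa$ and $m>10L$. Suppose that*
$$g=y_0e_1y_1\cdots e_ky_k,\qquad \|y_j\|\le L,\qquad e_j=a_{i_j}^{\pm m}.$$
*Put $p_j=y_0e_1\cdots y_{j-1}$ and $Y_j=p_jE_{i_j}$, and assume that $Y_j\ne Y_{j+1}$ for $1\le j<k$. Then*

(a) $|d_{Y_j}(1,g)-m|\le4L$ *for all $j$;*

(b) $d_Y(1,g)\le3L$ *for every other coset $Y$;*

(c) $Y_j\cap Y_l=\emptyset$ *whenever $|j-l|\ge2$.*

*Proof.* Put $q_j=p_je_j$, $q_0=1$ and $p_{k+1}=g$. Then $d_{Y_j}(p_j,q_j)=m$, and $d_Y(q_j,p_{j+1})\le L$ for every $Y$. We claim that
$$d_{Y_j}(z,p_j)\le2L\qquad\text{for }z\in\{1\}\cup Y_1\cup\dots\cup Y_{j-1}. \tag{2}$$

This is clear for $j=1$. For $j>1$ it suffices to show that $d_{Y_j}(z,q_{j-1})\le\kappa$. If $z\in Y_{j-1}$, this is (P2). Otherwise, induction gives
$$d_{Y_{j-1}}(z,p_j)\ge m-2L-L>\kappa,$$
and (P3) applies because $p_j\in Y_j$. This proves (2).

Symmetrically, $d_{Y_j}(q_j,z)\le2L$ for $z\in Y_{j+1}\cup\dots\cup Y_k\cup\{g\}$. The two estimates give (a). They also give (c): a point lying in cosets both before and after $Y_j$ would force $m\le4L$.

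For (b), fix $y\in Y$. By (a), for each $j$ at least one of $d_{Y_j}(1,y)$ and $d_{Y_j}(g,y)$ exceeds $\kappa$. By (P3), one of the following holds:
$$d_Y(1,z)\le\kappa\ \text{ for all }z\in Y_j,\qquad\text{or}\qquad d_Y(g,z)\le\kappa\ \text{ for all }z\in Y_j.$$
Let $j$ be the last index for which the first holds, or $j=0$ if there is none. Then
$$d_Y(1,g)\le d_Y(1,q_j)+d_Y(q_j,p_{j+1})+d_Y(p_{j+1},g)\le\kappa+L+\kappa.\qquad∎$$

### Lifting conjugating elements

Every element of $G*\langle t\rangle$ has a unique normal form
$$x_0t^{\varepsilon_1}x_1\cdots t^{\varepsilon_n}x_n,$$
where $x_i\in G$, $\varepsilon_i=\pm1$, and $x_i\ne1$ whenever $\varepsilon_i=-\varepsilon_{i+1}$. For a symmetric set $A\subseteq G$ containing $1$, let $W(A)$ consist of the elements with all $x_i\in A$. Then $W(A)^{-1}=W(A)$ and $W(A^i)W(A^j)\subseteq W(A^{i+j})$.

**Proposition 4.2.** *Let $A\ni1$ be symmetric and thin. There is a retraction $\sigma:G*\langle t\rangle\to G$ with the following properties.*

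(i) *The set $\sigma(W(A))$ is thin.*

(ii) *The map $\sigma$ is injective on $W(A^5)$.*

(iii) *Suppose that $\langle w\rangle,\langle w'\rangle\subseteq W(A)$, and that $\gamma\in G$ satisfies $\gamma\sigma(w)\gamma^{-1}=\sigma(w')$. Then there is $v\in G*\langle t\rangle$ with $\sigma(v)=\gamma$ and $vwv^{-1}=w'$.*

*Proof.* Let $L\geq\kappa$ bound $\|\cdot\|$ on $A^{10}$. Choose $m>10L$ and put
$$\sigma(t)=a_1^ma_2^ma_3^ma_4^m .$$
Substitute this into the normal form of an element of $W(A^{10})$. At each subword $txt^{-1}$ with $x\in E_4$, replace $a_4^mxa_4^{-m}$ by $x$. At each subword $t^{-1}xt$ with $x\in E_1$, replace $a_1^{-m}xa_1^m$ by $x$.

In these cases $x\ne1$, so $x\notin E_3$ and $x\notin E_2$, respectively. The resulting product therefore satisfies the hypotheses of Lemma 4.1. Call its sequence of cosets the *chain* of the element. The cosets in a chain are pairwise distinct, and every letter $t^{\pm1}$ contributes one of type 2 and one of type 3.

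Parts (a) and (b) of the lemma give (i). Part (a) shows that no element of $W(A^{10})\setminus G$ maps to $1$. This gives (ii).

For (iii), suppose first that $w=uxu^{-1}$ and $w'=u'x'u'^{-1}$ with $x,x'\in G$. Then $\gamma_0=\sigma(u')^{-1}\gamma\sigma(u)\in G$ conjugates $x$ to $x'$, and $v=u'\gamma_0u^{-1}$ works.

By symmetry, we may now assume that $w$ is not conjugate into $G$. The number of letters $t^{\pm1}$ in $w^n$ then tends to infinity with $n$.

We need the following observation. If cosets of types 2 and 3 in a chain intersect, they are consecutive by Lemma 4.1(c). They then come from the same letter, since consecutive cosets from different letters have equal types or have types 1 and 4. As $E_2\cap E_3=1$, their intersection is the single point
$$\sigma(u)\,a_1^ma_2^m. \tag{3}$$
Here $u$ is the prefix of the normal form ending just before the letter if it is $t$, and just after the letter if it is $t^{-1}$.

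Let $r$ be the number of cosets $Y$ with $d_Y(1,\gamma)>\kappa$. Choose $n$ such that $w^n$ has more than $2r$ letters $t^{\pm1}$, and put $g=\sigma(w^n)$ and $g'=\sigma(w'^n)$. Since $\gamma g=g'\gamma$, we have
$$d_Y(1,g)=d_{\gamma Y}(\gamma,g'\gamma)\le d_{\gamma Y}(\gamma,1)+d_{\gamma Y}(1,g')+d_{\gamma Y}(g',g'\gamma).$$
For all but at most $2r$ cosets $Y$, the first and last terms on the right are both at most $\kappa$.

Hence some letter of $w^n$ has cosets $Y,Z$ of types 2 and 3, neither of which is exceptional. Both $d_{\gamma Y}(1,g')$ and $d_{\gamma Z}(1,g')$ are then at least $m-6L>3L$. So $\gamma Y$ and $\gamma Z$ belong to the chain of $w'^n$.

These two cosets intersect. Comparing the points (3) gives $\gamma\sigma(u)=\sigma(u')$ for some $u,u'\in W(A)$. Put $v=u'u^{-1}$, so that $\sigma(v)=\gamma$. The elements $vwv^{-1}$ and $w'$ lie in $W(A^5)$ and have the same image. By (ii), they are equal. ∎

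## 5. Proof of Theorem 2

A nontrivial normal subgroup of a 2-transitive permutation group is transitive. So an infinite little projective group has no nontrivial finite normal subgroup. We now prove the converse for $G$.

Apply Proposition 4.2 with $A=\{1\}$, and fix $\tau=\sigma(t)$. The subgroup $\langle\tau\rangle$ is infinite cyclic and thin. It is malnormal by (iii), since $\langle t\rangle$ is malnormal in $G*\langle t\rangle$.

Call a subgroup $B\le G$ *good* if it is thin, contains $\tau^2$ but not $\tau$, and satisfies
$$B\cap\gamma B\gamma^{-1}=1\qquad\text{for all }\gamma\notin B\cup B\tau B .$$
On $X=G/B$, the element $\tau$ interchanges $\infty=B$ and $0=\tau B$. The displayed condition says that unjoined pairs have trivial stabilizers. Put $H(B)=B\cap\tau B\tau^{-1}$.

The subgroup $B_0=\langle\tau^2\rangle$ is good, and $H(B_0)=B_0$.

**Lemma 5.1.** *Let $B$ be good and let $g\notin B\cup B\tau B$. There are elements $b,b'\in G$ of infinite order such that $B'=\langle B,b,b'\rangle$ is the free product $B*\langle b\rangle*\langle b'\rangle$, is good, and satisfies $g\in B'\tau B'$. Moreover:*

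1. *If $g^{-1}\notin BgB$, then $H(B')=H(B)$ and $g=b\tau b'^{-1}$.*
2. *If $g^{-1}\in BgB$, then $H(B')=H(B)*\langle b'\rangle$. This case occurs only if $G$ has an involution.*

*Proof.* Put $x=g\infty$. In case 2, some element of $gB$ interchanges $\infty$ and $x$, and we replace $g$ by it. Its square fixes an unjoined pair, so it is an involution.

Apply Lemma 2.2 with $C=C'=1$, $D=\{\infty,0\}$, $f(\infty)=\infty$ and $f(0)=x$. Then $\widehat G=G*\langle t\rangle$. The graph for points has one vertex and two loops, which gives
$$\widehat B=B*\langle t\rangle*\langle t'\rangle,\qquad t'=g^{-1}t\tau .$$

The graph for pairs has two edges. They join the orbit of $(\infty,0)$ to the orbits of $(\infty,x)$ and $(x,\infty)$, whose vertex groups are trivial. Put $\widehat H=\widehat G_{(\infty,0)}$.

In case 1 these last two orbits are distinct. The component is a tree, and $\widehat H=H(B)$. Put $s=t'$.

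In case 2 they coincide. The component is a cycle, and $\widehat H=H(B)*\langle s\rangle$ with
$$s=\tau^{-1}t^{-1}gt=t'^{-1}t.$$

In both cases $\widehat B=B*\langle t\rangle*\langle s\rangle$. All other vertices of the graph for pairs are isolated. Together with Lemma 2.2(c), this shows that unjoined pairs of $\widehat X$ have trivial stabilizers.

Let $R=\{1,\tau,g\}$ and $A=RBR^{-1}$. This set is symmetric and thin. We claim that $\widehat B\subseteq W(A)$. Let $w=x_0t^{\varepsilon_1}\cdots t^{\varepsilon_n}x_n\in\widehat B$ be in normal form, and put $w_0=1$ and $w_i=x_0t^{\varepsilon_1}\cdots x_{i-1}t^{\varepsilon_i}$. The vertices $w_iG$ form the geodesic from $G$ to $wG$, which lies in $T_\infty$. By Lemma 2.2(a), both $w_i^{-1}\infty$ and $(w_ix_i)^{-1}\infty$ belong to $D\cup D'=R\infty$. Hence $x_i\in RBR^{-1}$, as claimed.

Take $\sigma$ from Proposition 4.2 for this set $A$, and put
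$$B'=\sigma(\widehat B),\qquad b=\sigma(t),\qquad b'=\sigma(s).$$
By (i), $B'$ is thin. By (ii), $\sigma$ is injective on $\widehat B\cup\tau\widehat B\tau^{-1}\cup\{\tau\}$. Hence $B'$ is the stated free product, $\tau\notin B'$, and $H(B')=\sigma(\widehat H)$. Also $g=\sigma(t)\tau\sigma(t')^{-1}$.

Finally, suppose that $B'\cap\gamma B'\gamma^{-1}\ne1$. By (iii), $\gamma=\sigma(v)$ for some $v$ with $\widehat B\cap v\widehat Bv^{-1}\ne1$. Then $v\in\widehat B\cup\widehat B\tau\widehat B$, so $\gamma\in B'\cup B'\tau B'$. Thus $B'$ is good. ∎

The next lemma will ensure that the root groups generate all of $G$.

**Lemma 5.2.** *Let $B$ be good and let $1\neq u\in G$. The normal closure of $u$ contains an element $g\notin B\cup B\tau B$ with $g^{-1}\notin BgB$.*

*Proof.* Let
$$w=(tut^{-1})(t^2ut^{-2})=tutut^{-2}.$$
Then $w\notin G$. Also $w^{-1}\notin BwB$: the coefficient $x_1$ in the normal form is $1$ for $w^{-1}$, and is $u$ for every element of $BwB$. Apply Proposition 4.2(ii) with $A=B\cup B\tau B\cup\{u^{\pm1}\}$, and take $g=\sigma(w)$. ∎

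**The construction.** Starting with $B_0$, we apply Lemma 5.1 repeatedly. At each step we have a decomposition
$$B_n=H(B_n)*F(S_n),$$
where $F(S_n)$ is free on $S_n$. In case 1 we add $b,b'$ to $S_n$, and in case 2 we add only $b$.

Perform one step with any $g\notin\langle\tau\rangle$, and fix $u\in S_1$. Enumerate $G$. Then alternate between the following two kinds of step.

- Apply Lemma 5.1 to the next element of $G$, unless it already lies in $B_n\cup B_n\tau B_n$.
- Apply Lemma 5.1 to an element provided by Lemma 5.2 for $u$. Denote the two new generators at the $i$-th step of this kind by $b_i,b_i'$.

Let $B$, $H$ and $S$ be the unions of the $B_n$, the $H(B_n)$ and the $S_n$. Then
$$G=B\sqcup B\tau B,\qquad H=B\cap\tau B\tau^{-1},\qquad B=H*F(S).$$
Thus $G$ is 2-transitive on the infinite set $X=G/B$, with two-point stabilizer $H$. A free factor is malnormal, so three-point stabilizers are trivial. In particular, the action is faithful. The group $H$ contains $\langle\tau^2\rangle$, with equality if $G$ has no involutions.

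Choose a sequence $(h_i)$ in $H$ in which every element of $H$ occurs. Define a retraction $\rho:B\to H$ by sending $b_i'$ to $h_i$ and all other elements of $S$ to $1$. Its kernel $U$ is free on the elements
$$h\,s\rho(s)^{-1}h^{-1}\qquad(h\in H,\ s\in S).$$
Lemma 2.1 gives a Moufang set with root group $U$.

The normal subgroup $G^\dagger$ contains $u$, so it contains every $b_i\tau b_i'^{-1}$. It also contains $b_i$ and $b_i'h_i^{-1}$, and hence $\tau h_i^{-1}$, for every $i$. It follows that $G^\dagger$ contains $\tau$ and $H$, so $G^\dagger=G$. The Hua subgroup is therefore $H\ne1$.

There are $2^{\aleph_0}$ choices of $(h_i)$, and they give distinct subgroups $U$. An isomorphism between two of the resulting Moufang sets is a permutation of $X$ normalizing $G$. The centralizer of $G$ in $\operatorname{Sym}(X)$ is trivial, so the normalizer embeds in $\operatorname{Aut}(G)$. If $G$ is finitely generated, this group is countable, and we obtain $2^{\aleph_0}$ isomorphism classes. ∎

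## 6. Proof of Theorem 3

Here we keep the point stabilizer fixed and pass to quotients of the ambient group. We use the following results on finitely generated groups. A subgroup $P\le G$ is *almost malnormal* if $P\cap gPg^{-1}$ is finite for all $g\notin P$.

**(R1)** A group that is hyperbolic relative to a hyperbolic subgroup is hyperbolic [O1]. A hyperbolic group is hyperbolic relative to an infinite subgroup $P$ if and only if $P$ is quasiconvex and almost malnormal [Bo, Theorem 7.11], [O1].

**(R2)** *Dehn filling.* Let $G$ be hyperbolic relative to $P$, and let $N\le G$ be finite. There is a finite set $\Phi\subseteq P\setminus\{1\}$ such that the following holds for every $K\trianglelefteq P$ disjoint from $\Phi$. The groups $P/K$ and $N$ embed in $\overline G=G/\langle\!\langle K\rangle\!\rangle$, and $\overline G$ is hyperbolic relative to $P/K$ [O2, Theorem 1.1]. Moreover, every element of finite order in $\overline G$ has a preimage that is elliptic on the relative Cayley graph [DGO, Theorem 7.19]. Such a preimage has finite order or is conjugate into $P$ [O1].

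**(R3)** *Small cancellation.* Let $G$ be hyperbolic relative to an infinite proper subgroup $P$, and assume that $G$ has no nontrivial finite normal subgroup. Let $1\ne M\trianglelefteq G$, and let $N\le G$ be finite. Then there is a quotient $\overline G$ in which $P$ and $N$ embed, which is hyperbolic relative to $P$, and onto which $M$ surjects. Every element of finite order in $\overline G$ is the image of an element of finite order.

Statement (R3) is [O3, Theorem 2.4], applied to the peripheral family $\{P,N\}$ and a finite generating set of $G$. The subgroup $M$ is suitable in the sense of that theorem by [AMO, Lemma 3.3 and Proposition 3.4]. Indeed, $M$ acts non-elementarily because it is infinite and normal, and the maximal finite subgroup that it normalizes is normal in $G$, hence trivial.

Now put $k=r-2\ge2$. Let $H=\langle h\rangle$ have order two, let $N=H\times\langle\tau\rangle$ be a Klein four-group, and let
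$$B=(F_k\times H)*\langle y\rangle$$
with $y$ of infinite order. The obvious retraction $\rho:B\to H$ has kernel
$$U=F_k*\langle y\rangle*\langle hyh\rangle\cong F_r .$$
The group $B$ is virtually free and has no nontrivial finite normal subgroup. Each of its nontrivial finite subgroups is conjugate to $H$.

Call a quotient $G$ of $G_0=B*_HN$ *admissible* if

- $B$ and $N$ embed in $G$;
- $G$ is hyperbolic relative to $B$;
- every nontrivial element of finite order in $G$ has order two.

The group $G_0$ is admissible, since it is an amalgam of $B$ with a finite group over a finite subgroup.

Let $G$ be admissible. Then $\tau\notin B$, because $B$ contains no Klein four-group. The group $B\cap\tau B\tau^{-1}$ is finite and contains $H$, so
$$B\cap\tau B\tau^{-1}=H. \tag{4}$$
A finite normal subgroup of $G$ is centralized by a finite-index subgroup of $B$. By almost malnormality it lies in $B$, so it is trivial. Thus (R3) gives:

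$(**)$ *For each $1\ne g\in G$ there is an admissible quotient of $G$ that is normally generated by the image of $g$.*

**Lemma 6.1.** *Let $G$ be admissible and let $g\in G$. There is an admissible quotient of $G$ in which the image of $g$ lies in $B\cup B\tau B$.*

*Proof.* We may assume that $(\infty,g\infty)$ is an unjoined pair of $G/B$. The group $C'=G_{\{\infty,g\infty\}}$ is a finite elementary abelian 2-group. Its subgroup $C'\cap B$ has order at most two and index at most two. So there is an embedding $\psi:C'\to N$ as in Corollary 2.3, and we obtain $\widehat G$ and $\widehat B$ with $g\in\widehat B\tau\widehat B$.

*The group $\widehat G$ is hyperbolic relative to $\widehat B$.* As an HNN extension of the hyperbolic group $G$ over a finite group, $\widehat G$ is hyperbolic and $G$ is undistorted in it. Hence $B$ is quasiconvex in $\widehat G$. By Corollary 2.3(i), $\widehat B$ is almost malnormal. By (R1), it remains to show that $\widehat B$ is quasiconvex.

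Use the Cayley graph for $t$ together with a finite generating set of $G$. Each edge of $T$ corresponds to a separating set of $t$-edges of uniformly bounded diameter. A geodesic between two elements of $\widehat B$ crosses these sets for all edges of the corresponding path in $T_\infty$. The vertices of $T_\infty$ are the $\beta G$ with $\beta\in\widehat B$, and its edges at the vertex $G$ form finitely many $B$-orbits. The geodesic therefore splits into segments, each of which has both endpoints uniformly close to one coset $\beta B$. Quasiconvexity of $B$ now gives quasiconvexity of $\widehat B$.

*For every finite $\Phi\subseteq\widehat B\setminus\{1\}$ there is a retraction $\widehat B\to B$ whose kernel avoids $\Phi$.* We use Corollary 2.3(ii), writing $F$ for a free group of rank one or two.

If $C'\cap B=1$, then $\widehat B=B*F$. Since finite sets are thin, one or two applications of Proposition 4.2(ii) give the retraction.

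Otherwise, each stable letter conjugates an involution of $B$ to an involution of $B$. After multiplying the stable letters on both sides by elements of $B$, we may assume that they centralize $h$. Then
$$\widehat B=\bigl((F_k*F)\times H\bigr)*\langle y\rangle .$$
Proposition 4.2(ii) gives retractions $F_k*F\to F_k$ that are injective on any prescribed finite set. Choose one whose induced retraction $\widehat B\to B$ kills no syllable of any element of $\Phi$. Its kernel avoids $\Phi$.

Now apply (R2) to $\widehat G$, with $P=\widehat B$ and with $K$ the kernel of such a retraction. The quotient contains $B$ and $N$ and is hyperbolic relative to $B$. Its elements of finite order have order at most two, because this is true in $\widehat G$ and in $B$. Since $t\in\widehat B$ maps into $B$, it is a quotient of $G$. It is therefore admissible, and the image of $g$ lies in $B\tau B$. ∎

Enumerate the elements of $G_0$. For each in turn, apply Lemma 6.1 to its current image, and then apply $(**)$ if that image is still nontrivial. Let $G$ be the direct limit of the resulting sequence of admissible quotients.

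The group $G$ is a quotient of $G_0$, so it is finitely generated. It is simple, since every nontrivial element normally generates it. Every equality in $G$ holds at some finite step, so $B$ and $N$ embed in $G$ and (4) still holds. Finally, $G=B\sqcup B\tau B$.

Thus $G$ acts faithfully and 2-transitively on $G/B$, with two-point stabilizer $H$. Lemma 2.1 gives a Moufang set with root group $U\cong F_r$. By simplicity, its little projective group is $G$ and its Hua subgroup is $H$. ∎
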